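# The singular set of asymptotically quasiconvex minimizers: a dimension bound and its sharpness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Isernia, Leone and Verde proved that minimizers of asymptotically quasiconvex integrals with general growth are locally Lipschitz on a dense open set. Under weaker hypotheses, we show that the singular points at which the gradient stays large form a set of Hausdorff dimension at most $n-\theta$. We also show that no better bound holds uniformly in the integrand: for every $n\ge2$, smooth strongly polyconvex integrals on $\mathbb R^{60\times n}$ have minimizers with singular sets of dimension arbitrarily close to $n$. These minimizers can be chosen Lipschitz, or with gradient blowing up on the whole singular set.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be open, $n\ge2$. Let $\varphi\in C^1[0,\infty)\cap C^2(0,\infty)$ be an $N$-function with
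$$(p_1-1)\varphi'(t)\le t\varphi''(t)\le(p_2-1)\varphi'(t),\qquad 1<p_1\le2\le p_2 .$$
Put
$$\varphi_a(t)=\int_0^t\frac{\varphi'(a+s)}{a+s}\,s\,ds,\qquad V(z)=\sqrt{\varphi'(|z|)/|z|}\;z .$$
We write $(g)_U$ for the mean of $g$ over $U$. A *minimizer* for $f:\mathbb R^{N\times n}\to\mathbb R$ is a map $u\in W^{1,\varphi}_{\rm loc}(\Omega,\mathbb R^N)$ such that $\int [f(Du+D\xi)-f(Du)]\,dx\ge0$ for all compactly supported $\xi\in W^{1,\varphi}(\Omega,\mathbb R^N)$.

### Known results

Isernia, Leone and Verde [ILV] assume:

- **(H1)** $f\in C^1(\mathbb R^{N\times n})\cap C^2(\mathbb R^{N\times n}\setminus\{0\})$.
- **(H2)** $|f(z)|\le C(1+\varphi(|z|))$.
- **(H3)** Outside a ball, $f$ equals a continuous $g$ such that $\int [g(z+D\xi)-g(z)]\ge c\int\varphi_{1+|z|}(|D\xi|)$ for all $z$ and all $\xi\in C_c^1$, with $c>0$.
- **(H4)** $|D^2f(z)|\le C\varphi''(|z|)$.
- **(H5)** $|D^2f(z+w)-D^2f(z)|\le C\varphi''(|z|)(|w|/|z|)^\beta$ for $|w|\le|z|/2$.

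They prove that a minimizer is $C^{1,\alpha}$ near every $L^2$-Lebesgue point of $V(Du)$ with large value, and hence locally Lipschitz on a dense open set. For power growth this is due to Scheven and Schmidt [SS] and to Carozza, Passarelli di Napoli, Schmidt and Verde [CPSV]. Angrisani [A] treats $(\varphi,\psi)$-growth. For the singular points with large gradient, these results give only Lebesgue measure zero.

For asymptotically convex integrands, [SS] shows that the non-Lipschitz set can have positive measure if $n\ge3$, and is empty if $n=2$.

For *globally* strongly quasiconvex integrands of power growth $p\ge2$, Kristensen and Mingione [KM] proved that the singular set of a Lipschitz minimizer has dimension less than $n$. De Filippis, Kristensen, Mingione and Strong [DKMS] recently removed the Lipschitz assumption by proving $V(Du)\in W^{s,2}_{\rm loc}$ for some $s>0$.

The largest singular sets known in that class have dimension $n-2$. They come from the planar point singularity of Guerra and Tione [GT], who record as a long-standing problem whether the bound of [KM] can be improved.

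### New results

Let $M\ge0$. We say that $f$ satisfies $(\mathrm A_M)$ if it is locally Lipschitz, is $C^2$ on $\{|z|>M\}$, and there are $\nu,L>0$ with the following property. For every $|A|>M$, the remainder $R_A(Y)=f(A+Y)-f(A)-Df(A)Y$ satisfies
$$\int R_A(D\xi)\ge\nu\int\varphi_{|A|}(|D\xi|)\quad\text{for all }\xi\in C_c^\infty,\tag{Q}$$
$$|DR_A(Y)|\le L\varphi_{|A|}'(|Y|)\quad\text{for a.e. }Y.\tag{L}$$
By Lemma 2.1, this holds for some $M$ whenever $f$ is locally Lipschitz, satisfies (H3), and is $C^2$ with (H4) outside a ball. Hypothesis (H5) is not needed.

**Theorem A.** *Let $f$ satisfy $(\mathrm A_M)$ and let $u$ be a minimizer. Let $\Omega_0$ be the largest open set on which $Du$ is continuous and $|Du|>M$. There are $\theta>0$ and $\Lambda\ge1$, depending only on $n,p_1,p_2,L/\nu$, such that*
$$\dim_{\mathcal H}\Big\{x\in\Omega\setminus\Omega_0:\ \liminf_{s\to0}\big(\varphi(|Du|)\big)_{B_s(x)}>\Lambda\varphi(M)\Big\}\le n-\theta.\tag{1.1}$$
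*Moreover, $u\in C^{1,\alpha}_{\rm loc}(\Omega_0)$ for all $\alpha<1$, and $|Du|\le M$ a.e. outside $\Omega_0$. In particular, $u$ is locally Lipschitz on the dense open set $\Omega\setminus\partial\Omega_0$. If $M=0$, then $V(Du)\in W^{s,2}_{\rm loc}(\Omega)$ for $0<s<\theta/2$.*

This contains the main theorem of [ILV]. The last assertion extends the fractional differentiability in [DKMS], for autonomous integrands, to general growth, including subquadratic and degenerate growth.

In the next two theorems, $\varphi(t)=t^2$, $N=60$, $n\ge2$ is arbitrary, and $\Omega=D_1\times(-1,1)^{n-2}$. Here $D_s\subset\mathbb R^2$ is the open disc of radius $s$ about $0$.

**Theorem B.** *Let $d<n$. There are an integrand $f\in C^\infty(\mathbb R^{60\times n})$ with*
$$f-|\cdot|^2\ \text{nonnegative and polyconvex},\qquad |D^jf(z)|\le C_j(1+|z|)^{2-j}\quad(j\ge0),$$
*a relatively closed set $\Sigma\subset\Omega$ with $\dim_{\mathcal H}\Sigma>d$, and a minimizer $u\in W^{1,2}(\Omega)\cap C^\infty(\Omega\setminus\Sigma)$. Either of the following can be arranged:*

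*(a) $u$ is Lipschitz, but is not $C^1$ near any point of $\Sigma$.*

*(b) $(|Du|)_{B_s(x)}\to\infty$ as $s\to0$, for every $x\in\Sigma$.*

These integrands satisfy (H1)–(H5). Thus the codimension in Theorem A, in [KM] and in [DKMS] has no positive lower bound depending only on $n$, $N$ and the growth. This answers the problem recorded in [GT] for $N=60$. We have not tried to minimize $N$.

**Theorem C.** *Each of the following occurs for a smooth integrand satisfying (H1)–(H5).*

*(a) For every compact nowhere dense $F\subset D_1$, some minimizer is not Lipschitz near any point of $F\times(-1,1)^{n-2}$.*

*(b) For some minimizer, the set $\{x:\limsup_{s\to0}(|Du|)_{B_s(x)}=\infty\}$ has Hausdorff dimension $n$.*

By (a), the non-Lipschitz set can have positive measure already for $n=2$, unlike in the asymptotically convex case. By (b), the $\liminf$ in (1.1) cannot be replaced by a $\limsup$.

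**Sources of ideas.** The use of Caccioppoli's inequality across scales comes from [KM, DKMS]. We replace the Dorronsoro estimates used there by an identity for Jensen gaps, which can be localized to the set where the gradient stays large. Building an integrand around the gradient range of a map by means of null Lagrangians follows [SY, GT]. The self-similar construction of Section 4 is the main new ingredient.

## 2. Proof of Theorem A

Each $\psi=\varphi_a$ satisfies the same index bounds as $\varphi$. Hence $\psi(t)\approx t\psi'(t)$ and $\psi(st)\le\max\{s^{p_1},s^{p_2}\}\psi(t)$, uniformly in $a$.

Put $\Phi(z)=\varphi(|z|)$ and $\mathsf B(Z,A)=\Phi(Z)-\Phi(A)-D\Phi(A)(Z-A)$. We use the standard estimates
$$\mathsf B(Z,A)\approx\varphi_{|A|}(|Z-A|)\approx|V(Z)-V(A)|^2,\tag{2.1}$$
$$\varphi_{|A'|}(t)\le C\varphi_{|A|}(t)+C|V(A)-V(A')|^2,\tag{2.2}$$
with constants depending only on $p_1,p_2$; see [DE] and [ILV, §§2–3]. The first equivalence follows by integrating $(D\Phi(Z)-D\Phi(A))(Z-A)\approx\varphi_{|A|}(|Z-A|)$ along a segment.

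Let $Q_r(x)=x+(-r,r)^n$. The excess on a cube $Q$ is
$$e(Q)=(\Phi(Du))_Q-\Phi((Du)_Q)=\min_A\,(\mathsf B(Du,A))_Q\approx\big(|V(Du)-(V(Du))_Q|^2\big)_Q.\tag{2.3}$$
The minimum is attained at $A=(Du)_Q$.

**Lemma 2.1.** *Suppose $f$ is locally Lipschitz, satisfies (H3), and is $C^2$ with (H4) outside a ball. Then $(\mathrm A_M)$ holds for some $M$.*

*Proof.* Integration along rays gives $|Df(z)|\le C(1+\varphi'(|z|))$ a.e. Let $|A|$ be large. For $|Y|\le|A|/2$, (L) follows from (H4). For $|Y|>|A|/2$, it follows from $\varphi'_{|A|}(|Y|)\ge\frac13\varphi'(|A|+|Y|)$.

The function $f-g$ is bounded and has bounded support. If it is nonzero at $A+Y$, then $|Y|\ge|A|/2$, so $\varphi_{|A|}(|Y|)\ge c\varphi(|A|)$. Thus $|f-g|(A+Y)\le o(1)\varphi_{|A|}(|Y|)$ as $|A|\to\infty$, uniformly in $Y$. Since $\varphi_{1+|A|}\approx\varphi_{|A|}$, (H3) gives (Q). ∎

From now on $f$ satisfies $(\mathrm A_M)$ and $u$ is a minimizer. The next two lemmas adapt classical arguments [E, DLSV] to these hypotheses.

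**Lemma 2.2.** *If $Q_r\subset\Omega$ and $\ell$ is affine with gradient $A$, then*
$$\int_{Q_{r/2}}\varphi_{|A|}(|Du-A|)\le C\int_{Q_{3r/4}}\varphi_{|A|}\Big(\frac{|u-\ell|}r\Big)+Cr^n\varphi(M)\mathbf 1_{\{|A|\le M\}},$$
*where $C=C(n,p_1,p_2,L/\nu)$.*

*Proof.* Let $|A|>M$, $\psi=\varphi_{|A|}$ and $w=u-\ell$. For $r/2\le s<t\le3r/4$, take a cutoff $\eta$ between $Q_s$ and $Q_t$, and set $\xi=\eta w$, $\zeta=w-\xi$. Minimality gives $\int_{Q_t}R_A(Dw)\le\int_{Q_t}R_A(D\zeta)$. Condition (Q) extends to $\xi$ by density, so
$$\nu\int_{Q_s}\psi(|Dw|)\le\int_{Q_t}\big[R_A(D\xi)-R_A(Dw)+R_A(D\zeta)\big].$$
The integrand on the right vanishes on $Q_s$, and $|R_A(Y)|\le L\psi(|Y|)$. Therefore
$$\int_{Q_s}\psi(|Dw|)\le C\int_{Q_t\setminus Q_s}\psi(|Dw|)+C\Big(\frac r{t-s}\Big)^{p_2}\int_{Q_{3r/4}}\psi(|w|/r).$$
Hole filling and the standard iteration lemma [G, Lemma 6.1] give the claim.

If $|A|\le M$, apply this case to an affine map with gradient $A'$, $|A'|>M$, that agrees with $\ell$ at the centre. By (2.1) and (2.2), changing back to $\ell$ and $A$ costs at most $Cr^n|V(A)-V(A')|^2\le Cr^n\varphi(|A'|)$. Let $|A'|\downarrow M$. ∎

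**Lemma 2.3.** *If $|z_0|>M$ and $(|V(Du)-V(z_0)|^2)_{Q_r(x_0)}\to0$ as $r\to0$, then $x_0\in\Omega_0$. Moreover, for each $\alpha<1$, $u$ is $C^{1,\alpha}$ near $x_0$.*

*Proof.* Fix a closed ball $\mathcal A\subset\{|z|>M\}$ centred at $z_0$, and let $\psi=\varphi_{|z_0|}$. Constants may now depend on $\mathcal A$. We have $\varphi_{|A|}\approx\psi$ for $A$ near $\mathcal A$, and $\psi(t)\approx t^2$ for $t\le1$.

We claim there is $C_*$ such that for every $\tau\in(0,\frac14)$ there is $\varepsilon>0$ with
$$(Du)_{Q_r}\in\mathcal A,\quad e(Q_r)<\varepsilon\quad\Longrightarrow\quad e(Q_{\tau r})\le C_*\tau^2e(Q_r).\tag{2.4}$$
Consider cubes $Q_{r_h}(x_h)$ on which $Du$ has means $A_h\to A$ in $\mathcal A$ and excesses $0<t_h^2\to0$. Set
$$v_h(y)=\frac{u(x_h+r_hy)-(u)_{Q_{r_h}(x_h)}-r_hA_hy}{r_ht_h},\qquad\psi_h(t)=\frac{\psi(t_ht)}{t_h^2}.$$
Then $\psi_h(1)\approx1$, and Poincaré's inequality gives $\int_{Q_1}[\psi_h(|v_h|)+\psi_h(|Dv_h|)]\le C$. Along a subsequence, $v_h\to v$ weakly in $W^{1,p_1}$ and a.e. By the chain rule and Young's inequality, $\psi_h(|v_h|)$ is bounded in $W^{1,1}$, so it is equi-integrable.

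For $\xi\in C_c^\infty(Q_1)$, minimality gives
$$0\le t_h^{-2}\int_{Q_1}\big[R_{A_h}(t_hDv_h+t_hD\xi)-R_{A_h}(t_hDv_h)\big].$$
The set $\{|Dv_h|>t_h^{-1/2}\}$ has measure tending to zero. By (L), its contribution is at most $C_\xi t_h^{1/2}\int\psi_h(|Dv_h|)$ in absolute value. On its complement we use the continuity of $D^2f$ at $A$. In the limit,
$$\int \big[D^2f(A)(Dv,D\xi)+\tfrac12D^2f(A)(D\xi,D\xi)\big]\ge0 .$$
Scaling $\xi$ shows that $v$ solves the linear system with coefficients $D^2f(A)$. By (Q), this system satisfies the Legendre–Hadamard condition uniformly for $A\in\mathcal A$. Hence $v$ is smooth and $\|v\|_{C^2(Q_{1/2})}\le C$.

By Vitali's theorem, $\int_{Q_{1/2}}\psi_h(|v_h-v|)\to0$. Lemma 2.2 with gradient $A_h+t_hDv(0)$ now yields
$$\limsup_h\frac{e(Q_{\tau r_h}(x_h))}{t_h^2}\le C\limsup_h\Big(\psi_h\big(|v_h-v(0)-Dv(0)y|/\tau\big)\Big)_{Q_{2\tau}}\le C\tau^2 .$$
This proves (2.4) by contradiction.

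Choose $\tau$ with $C_*\tau^2\le\tau^{2\alpha}$. Under the hypotheses of (2.4), the means of $Du$ on $Q_r$ and $Q_{\tau r}$ differ by at most $C_\tau e(Q_r)^{1/2}$. So for a small fixed $r$ and all $x$ near $x_0$, (2.4) can be iterated on the cubes $Q_{\tau^kr}(x)$, with all means staying in $\mathcal A$. By (2.3) and Campanato's criterion, $V(Du)$ is $C^\alpha$ near $x_0$. There $Du$ takes values in $\mathcal A$, so it is $C^\alpha$ too. ∎

The key step is the following averaged decay, which requires no smallness of the excess.

**Proposition 2.4.** *There are $\Lambda\ge1$, $\kappa\in(\frac12,1)$ and an integer $b\ge4$, depending only on $n,p_1,p_2,L/\nu$, with the following property. Let $S\subset\Omega$ and $r_0>0$ satisfy $\bigcup_{x\in S}Q_{2r_0}(x)\Subset\Omega$ and*
$$(\Phi(Du))_{B_s(x)}\ge\Lambda\varphi(M)\qquad(x\in S,\ 0<s\le r_0).$$
*Put $\tilde e(x,r)=e(Q_r(x))$ if $Q_r(x)$ meets $S$, and $\tilde e(x,r)=0$ otherwise. Then $T(r)=\int_{\mathbb R^n}\tilde e(x,r)\,dx$ satisfies*
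$$T(r/b)\le\kappa T(r)\qquad(0<r\le r_0).$$

*Proof.* Let $b$ be a multiple of $4$, and suppose $Q=Q_r(x)$ meets $S$. Divide $Q$ into the $b^n$ cubes $Q^j=Q_{r/b}(x+rh_j)$. Let $I$ index those contained in $Q_{r/2}(x)$, so that $\#I=2^{-n}b^n$.

Write $A=(Du)_Q$, $A_j=(Du)_{Q^j}$ and $\psi=\varphi_{|A|}$. Directly from (2.3),
$$e(Q)=b^{-n}\sum_je(Q^j)+\Delta,\qquad\Delta=b^{-n}\sum_j\mathsf B(A_j,A)\approx b^{-n}\sum_j\psi(|A_j-A|).\tag{2.5}$$

Let $w(y)=u(y)-Ay$, and let $w_\sigma$ be its mollification at scale $\sigma r$, with $\sigma<\frac14$. Jensen's inequality gives
$$\int_{Q_{3r/4}}\psi(|w-w_\sigma|/r)\le\sigma\int_Q\psi(|Dw|).$$
On each $Q^j$ write $Dw=(A_j-A)+(Du-A_j)$. The second term has mean zero on $Q^j$, and the mollifier oscillates by at most $C_\sigma r^{-n}/b$ there. Therefore
$$\sup_{Q_{3r/4}}|Dw_\sigma|\le C_\sigma\Big(b^{-n}\sum_j|A_j-A|+b^{-1}(|Dw|)_Q\Big).$$
Apply Lemma 2.2 with $\ell(y)=Ay+w_\sigma(x)$, and use Jensen's inequality again:
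$$b^{-n}\sum_{j\in I}e(Q^j)\le\Big(C\sigma+\frac{C_\sigma}b\Big)e(Q)+C_\sigma\Delta+C\varphi(M)\mathbf 1_{\{|A|\le M\}}.$$

Suppose $Q_{r/2}(x)$ meets $S$. Then $(\Phi(Du))_Q\ge c_n\Lambda\varphi(M)$, so $|A|\le M$ implies $e(Q)\ge(c_n\Lambda-1)\varphi(M)$. Choose $\sigma$ small, and then $b$ and $\Lambda$ large. With $\tilde e_j=\tilde e(x+rh_j,r/b)$, we obtain
$$b^{-n}\sum_{j\in I}\tilde e_j\le2^{-n-1}e(Q)+C_1\Delta .$$
If $Q_{r/2}(x)$ misses $S$, this is trivially true, because the left side vanishes.

By (2.5), $\Delta\le e(Q)-b^{-n}\sum_j\tilde e_j$. Hence
$$b^{-n}\sum_j\big(C_1+\mathbf 1_I(j)\big)\,\tilde e(x+rh_j,r/b)\le(C_1+2^{-n-1})\,\tilde e(x,r).$$
This also holds when $Q$ misses $S$, since both sides then vanish. Integrating in $x$ gives the claim with $\kappa=(C_1+2^{-n-1})/(C_1+2^{-n})$. ∎

*Proof of Theorem A.* Lemma 2.3 gives $u\in C^{1,\alpha}_{\rm loc}(\Omega_0)$. With Lebesgue's differentiation theorem, it also gives $|Du|\le M$ a.e. outside $\Omega_0$.

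Define $\theta$ by $\kappa=b^{-\theta}$. The set in (1.1) is a countable union of sets $S$ as in Proposition 2.4. Fix one of them and put $r_k=b^{-k}r_0$. Then $T(r_k)\le Cr_k^\theta$. For $\gamma>0$, let
$$F_k=\{x_0\in S:\ e(Q_{r_k/2}(x_0))>r_k^\gamma\}.$$
If $x_0\in F_k$, then (2.3) gives $\tilde e(\cdot,r_k)\ge2^{-n}r_k^\gamma$ on $Q_{r_k/2}(x_0)$. Taking a maximal disjoint family of such cubes, we see that $F_k$ is covered by at most $Cr_k^{\theta-\gamma-n}$ cubes of side $2r_k$. Thus
$$\dim_{\mathcal H}\Big(\limsup_kF_k\Big)\le n-\theta+\gamma .$$

Suppose $x_0\in S$ lies in only finitely many $F_k$. By (2.3), the means of $V(Du)$ on $Q_{r_k/2}(x_0)$ converge to some $V(z_0)$, and $(|V(Du)-V(z_0)|^2)_{Q_s(x_0)}\to0$. By (2.1), $(\Phi(Du))_{B_s(x_0)}\to\Phi(z_0)$, so $|z_0|>M$. Lemma 2.3 gives $x_0\in\Omega_0$, a contradiction. Hence $S\subset\limsup_kF_k$, and (1.1) follows as $\gamma\to0$.

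If $M=0$, any compact $S\subset\Omega$ is allowed in Proposition 2.4. Let $y\in S$ and $|h|\le r_k/2$. For $x\in Q_{r_k/2}(y)$, compare $V(Du(y))$ and $V(Du(y+h))$ with $(V(Du))_{Q_{r_k}(x)}$. Averaging in $x$ and integrating in $y$ gives
$$\int_S|V(Du(y+h))-V(Du(y))|^2\,dy\le CT(r_k).$$
So the left side is $O(|h|^\theta)$, and $V(Du)\in W^{s,2}_{\rm loc}$ for $s<\theta/2$. ∎

## 3. Integrands that vanish on a given cone

A *null form* is a linear combination $P$ of $2\times2$ minors. The integral $\int P(Du)$ depends only on the boundary values of $u\in W^{1,2}$. A quadratic form is *admissible* if it is the sum of a positive semidefinite form and a null form.

A function $F$ is *$c$-polyconvex at $A$* if, for some linear $\ell$ and some null form $P$,
$$F(A+Y)\ge F(A)+\ell(Y)+P(Y)+c|Y|^2\qquad\text{for all }Y.$$
If this holds at every $A$, then $F-c|\cdot|^2$ is a supremum of polyaffine functions, and so is polyconvex.

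Let $K\subset\mathbb R^{N\times n}$ be closed, with $\mathbb RK=K\ne\{0\}$. Let $\mathbb S$ be the unit sphere of $\mathbb R^{N\times n}$. Consider two conditions.

- **(K1)** For every $A_0\in K\setminus\{0\}$ there are an open cone $U\ni A_0$, a smooth positively $1$-homogeneous map $\Pi:U\to\mathbb R^{N\times n}$ fixing each point of $K\cap U$, and a null form $P$, such that
$$P(Z-A)\ge|Z-A|^2\qquad\text{for all }A\in K\cap U,\ Z\in K\cup\Pi(U).$$
- **(K2)** For every $A\notin K$ there is an admissible $q$ with $q(A)>0$ and $q\le0$ on $K$.

Letting $Z\to\infty$ along rays shows that each $P$ in (K1) satisfies $P\ge|\cdot|^2$ on $K$. Fix one such form $P_0$.

**Proposition 3.1.** *Assume (K1) and (K2). There is $f\in C^\infty(\mathbb R^{N\times n})$, $1$-polyconvex at every point and positively $2$-homogeneous on $\{|Z|\ge1\}$, such that*
$$f\ge0,\qquad f=0\ \text{ on }K\cap\{|Z|\ge1\},\qquad f+2P_0\ge|\cdot|^2 .$$

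*Proof.* **Step 1: near $K$.** Cover $K\cap\mathbb S$ by finitely many cones $U_l$ from (K1). Choose nonnegative $\omega_l\in C_c^\infty(U_l\cap\mathbb S)$ with $\sum\omega_l>0$ on $K\cap\mathbb S$. Choose a nonnegative $\omega\in C^\infty(\mathbb S)$ whose zero set is exactly $K\cap\mathbb S$. Define
$$f_0(Z)=\omega(Z)+\sum_l\omega_l(Z)|Z-\Pi_l(Z)|^2\qquad(Z\in\mathbb S),$$
and extend $f_0$ positively $2$-homogeneously. Then $f_0$ is nonnegative, belongs to $C^{1,1}$, is smooth away from $0$, and has zero set $K$.

Fix $A\in K\cap\mathbb S$. Take $l$ with $\omega_l(A)>0$, and let $\Pi,P$ be the corresponding objects. We claim that, for large $\mu$,
$$\mu f_0(Z)+P(Z-A)\ge\tfrac12|Z-A|^2\qquad\text{for all }Z.\tag{3.1}$$
For $Z$ near $A$, the form $P-|\cdot|^2$ is nonnegative at $\Pi(Z)-A$. Young's inequality therefore gives
$$P(Z-A)\ge\tfrac12|Z-A|^2-C|Z-\Pi(Z)|^2 .$$
So (3.1) holds in a fixed neighbourhood of $A$ for all large $\mu$.

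Suppose (3.1) fails at points $Z_\mu$ with $\mu\to\infty$. If a subsequence converges, its limit $Z$ lies in $K\setminus\{A\}$ and satisfies $P(Z-A)\le\frac12|Z-A|^2$. Otherwise, a subsequence of $Z_\mu/|Z_\mu|$ converges to some $Z\in K\cap\mathbb S$ with $P(Z)\le\frac12$. Both cases contradict (K1), which proves (3.1).

Let $R^0_A(Y)=f_0(A+Y)-f_0(A)-Df_0(A)Y$. For $\frac12\le|A|\le2$,
$$|\partial_AR^0_A(Y)|=|Df_0(A+Y)-Df_0(A)-D^2f_0(A)Y|\le C|Y|^2 .$$
Indeed, use Taylor's formula if $|Y|\le\frac14$, and the $C^{1,1}$ bound otherwise. Since $f_0$ and $Df_0$ vanish on $K$, (3.1) now shows that $f_0$ is $\frac1{4\mu}$-polyconvex at all points near $A$.

By compactness and homogeneity, after multiplying $f_0$ by a constant, $f_0$ is $2$-polyconvex at every point of an open cone $U_0\supset K\setminus\{0\}$.

**Step 2: away from $K$.** For $A\notin K$, take $q$ from (K2). For small $\varepsilon>0$, the form $q+\varepsilon(|\cdot|^2-2P_0)$ is positive at $A$, at most $-\varepsilon|\cdot|^2$ on $K$, and $\varepsilon$-polyconvex everywhere.

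By compactness of $\mathbb S\setminus U_0$, large multiples of finitely many of these forms give quadratic forms $q_1,\dots,q_s$, each $2$-polyconvex everywhere, with
$$q_l\le-2|\cdot|^2\ \text{ on }K,\qquad\max_{1\le l\le s}q_l>f_0+2\ \text{ on }\mathbb S\setminus U_0 .$$
Put $q_0=f_0$. Let $\eta\in C_c^\infty(-1,1)$ be an even probability density, and form the regularized maximum
$$f_1(Z)=\int\max_{0\le l\le s}\big(q_l(Z)+h_l|Z|^2\big)\prod_{l=0}^s\eta(h_l)\,dh .$$
This is $|Z|^2$ times a smooth function of the ratios $q_l(Z)/|Z|^2$. So it is positively $2$-homogeneous and smooth away from $0$. Also $f_1\ge f_0$. On $K$ the maximum is attained at $l=0$, so $f_1=0$ there.

Fix $A\neq0$. For each $h$, let $l(h)$ be the least index attaining the maximum at $A$. The index $0$ can occur only if $A\in U_0$. Hence $q_{l(h)}+h_{l(h)}|\cdot|^2$ is $1$-polyconvex at $A$. The integral of these functions over $h$ lies below $f_1$ and equals $f_1$ at $A$. Thus $f_1$ is $1$-polyconvex at $A$.

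**Step 3: the origin.** On $\mathbb S$, the form $|\cdot|^2-2P_0$ is negative near $K$, and $f_1$ is positive off $K$. So for small $\varepsilon\in(0,1)$, the form $q=\varepsilon(|\cdot|^2-2P_0)$ satisfies $f_1-q\ge3\delta|\cdot|^2$ for some $\delta>0$. Set
$$f(Z)=\frac1\varepsilon\int\max\{f_1(Z),\,q(Z)+\delta(2+h)\}\,\eta(h)\,dh .$$
Then $\varepsilon f=q+2\delta$ near $0$, and $\varepsilon f=f_1$ for $|Z|\ge1$. The function $f$ is smooth, and $\varepsilon f\ge f_1\ge\max\{0,q\}$. The argument at the end of Step 2 shows that $f$ is $1$-polyconvex at every point. ∎

**Lemma 3.2.** *Let $K'=\mathbb RK'$ be closed. Suppose a null form $P$ satisfies $P(Z-Z')\ge|Z-Z'|^2$ for all $Z,Z'\in K'$. Then $K'$ satisfies (K2).*

*Proof.* View quadratic forms as linear functionals on symmetric tensors, by $\langle q,Z\otimes Z\rangle=q(Z)$. The dual $\mathcal P^*$ of the convex cone $\mathcal P$ of admissible forms consists of the positive semidefinite tensors annihilated by all null forms.

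Let $A\notin K'$. Let $H$ be the compact convex hull of $-A\otimes A$ and the tensors $Z\otimes Z$ with $Z\in K'\cap\mathbb S$. If $H\cap\mathcal P^*=\emptyset$, separation gives $q\in\overline{\mathcal P}$ that is negative on $H$. A nearby element of $\mathcal P$ then has the required properties.

Otherwise, a nontrivial combination $\sum_lZ_l\otimes Z_l-aA\otimes A$ lies in $\mathcal P^*$, where $Z_l\in K'$ and $a\ge0$. Since $P\ge|\cdot|^2$ on $K'$, we have $a>0$, and we may take $a=1$. Then $\sum P(Z_l)=P(A)$, and $(A\cdot Y)^2\le\sum(Z_l\cdot Y)^2$ for all $Y$. The last inequality means that $A=\sum s_lZ_l$ with $\sum s_l^2\le1$. By Lagrange's identity,
$$\sum_{l<l'}|s_{l'}Z_l-s_lZ_{l'}|^2\le\sum_{l<l'}P(s_{l'}Z_l-s_lZ_{l'})=\Big(\sum s_l^2\Big)\sum P(Z_l)-P(A)\le0 .$$
Since $A\ne0$, some $s_{l'}$ is nonzero. All the $Z_l$ are then multiples of $Z_{l'}$. So $A\in K'$, a contradiction. ∎

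## 4. A self-similar cone

In this section $n=2$ and $\mathbb R^2=\mathbb C$. For $v,w\in\mathbb R^2$ we write $v\wedge w=v_1w_2-v_2w_1$.

We construct a cone $K=K_1\cup K_2$ in which each $K_i$ satisfies the hypothesis of Lemma 3.2. Additional null forms will reduce (K1) and (K2) for $K$ to statements about a single $K_i$.

### 4.1. Geometry

Fix $0<r<1/300$. Let $c_1,\dots,c_k$ be the points of $(10r\mathbb Z)^2\cap[-\frac1{30},\frac1{30}]^2$, and put $S_j(z)=c_j+rz$. The discs $S_j(\overline D_4)$ are disjoint and lie in $D_{1/10}$. We have
$$300^{-2}\le kr^2\le1/1600 .$$
The attractor $\mathcal C$ of the maps $S_j$ is a Cantor set of measure zero. By the dimension formula for self-similar sets with disjoint pieces [F, Ch. 9],
$$\dim_{\mathcal H}\mathcal C=\frac{\log k}{\log(1/r)}\longrightarrow2\qquad(r\to0).\tag{4.1}$$
Fix any weights $\lambda_j\in[\frac12,2]$. Then $\varrho:=\sum_j\lambda_j^2r^2<1$. Put
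$$O=D_4\setminus\bigcup_jS_j(\overline D_1),\qquad W=\overline D_1\setminus\bigcup_jS_j(D_1).$$

The *shadow* of a set $X\subset O$ is $\widehat X=X\cup\bigcup_jS_j(X)$. We call $X$ *simple* if $X,S_1(X),\dots,S_k(X)$ are pairwise disjoint.

The sets
$$L_1=\{\tfrac34\le|z|\le\tfrac32\},\qquad L_2=\overline D_{1/2}\setminus\bigcup_jS_j(D_2)$$
are compact, connected, simple subsets of $O$ with disjoint shadows. The closures of $W\setminus\widehat L_1$ and $W\setminus\widehat L_2$ are
$$W_1=\overline D_{3/4}\setminus\bigcup_jS_j(D_{3/2}),\qquad W_2=\{\tfrac12\le|z|\le1\}\cup\bigcup_jS_j(\{1\le|z|\le2\}).$$
They cover $W$.

We also use two interlocking combs:
$$L_+=\Big(\{-\tfrac1{10}\}\times[-\tfrac1{10},3]\Big)\cup\bigcup_j\Big([-\tfrac1{10},\tfrac1{20}]\times\{\operatorname{Im}c_j+3r\}\Big),\qquad L_-=-L_+ .$$
They are disjoint compact connected subsets of $O$, and each meets both $L_1$ and $L_2$. The comb $L_\pm$ contains $z_\pm=\pm(-\frac1{10},3)$ and all the points $S_j(z_\pm)$.

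Their shadows are disjoint. Indeed, $S_j(L_-)$ lies in $D_{1/10}$, so it misses the vertical segment of $L_+$. Its heights lie in $\operatorname{Im}c_j+[-3r,r/10]$, whereas the horizontal segments of $L_+$ have heights in $3r+10r\mathbb Z$. Symmetrically, $S_j(L_+)$ misses $L_-$.

Choose thin connected open neighbourhoods $U_1,U_2,U_+,U_-\subset O$ of these four sets, such that $U_1$ and $U_2$ are simple and
$$\widehat U_1\cap\widehat U_2=\emptyset,\qquad\widehat U_+\cap\widehat U_-=\emptyset.\tag{4.2}$$
Each $U_\pm$ is the union of the two simple open sets $U_\pm\cap D_1$ and $U_\pm\setminus\overline D_{1/2}$.

### 4.2. Forty-eight components with prescribed Jacobians

For a function $h$ on $\mathbb C$, put $\mathcal Th=h+\sum_j\lambda_j^2\,h\circ S_j^{-1}$.

For $\sigma\in\{+,-\}$, choose a smooth bump $\psi_\sigma$ supported so close to $z_\sigma$ that it vanishes on $\overline D_1$ and
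$$h_\sigma:=\psi_\sigma-\sum_j\lambda_j^2\,\psi_\sigma\circ S_j^{-1}\in C_c^\infty(U_\sigma).$$
Since $\int h_\sigma=(1-\varrho)\int\psi_\sigma$, we can normalize so that $\int h_\sigma=1$. The sets $S_jS_l(D_4)$ miss $W$, so
$$\mathcal Th_\sigma=\psi_\sigma-\sum_{j,l}\lambda_j^2\lambda_l^2\,\psi_\sigma\circ(S_jS_l)^{-1}=0\quad\text{on }W.\tag{4.3}$$

For $i\in\{1,2\}$, choose a nonnegative $g_i\in C_c^\infty(U_i)$, positive on $L_i$, with $\int g_i=1$. Choose also $b_{i\sigma}\in C_c^\infty(U_i\cap U_\sigma)$ with integral $1$.

On a connected open set, every smooth compactly supported function of integral zero is the divergence of a smooth compactly supported field. Apply this to $g_i-b_{i\sigma}$ on $U_i$, and to $b_{i\sigma}-h_\sigma$ on $U_\sigma$. Split the second field in two by a partition of unity. Then $g_i-h_\sigma$ is the sum of the divergences of three fields, each compactly supported in a simple open subset of $U_i$ or $U_\sigma$.

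For such a field $X$, take a cutoff $\chi$ supported in the same simple set and equal to $1$ near $\operatorname{supp}X$. Then
$$\operatorname{div}X=\nabla X^1\wedge\nabla(\chi x_2)+\nabla(\chi x_1)\wedge\nabla X^2 .$$
We obtain a list $\mathcal I_{i\sigma}$ of six pairs $(a,a')$ of real test functions with
$$\sum_{(a,a')\in\mathcal I_{i\sigma}}\nabla a\wedge\nabla a'=g_i-h_\sigma.\tag{4.4}$$
Each pair is supported in a simple subset of $U_i$ or of $U_\sigma$. We label it $i$ or $\sigma$ accordingly. The four lists contain $48$ functions in total.

### 4.3. The cone

Choose $\chi_1\in C_c^\infty(\operatorname{int}W)$ equal to $1$ near $W_1$. Choose $\chi_2\in C_c^\infty(\{\frac14<|z|<4\})$ equal to $1$ near $\{\frac12\le|z|\le2\}$.

For $m\in\mathbb R$, define $\Psi_m\in C_c^\infty(O,\mathbb R^{60})$ as follows. Its components are the $48$ functions above, which do not depend on $m$, and the two *blocks*
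$$\chi_i(z)\,(z,\ z^2/2,\ mz)\in\mathbb C^3,\qquad i=1,2 .$$
Let $\tau_j(m)=(m+2j-1)/(2k+1)$. The intervals $\tau_j([0,1])$ are disjoint subsets of $[0,1]$. The parameter $m$ will record the position in the Cantor construction. Set
$$G(y,m)=(D\Psi_m)(y)+\sum_j\lambda_j\,(D\Psi_{\tau_j(m)})(S_j^{-1}y),$$
$$K_i=\{tG(y,m):\ t\in\mathbb R,\ y\in W_i,\ m\in[0,1]\},\qquad K=K_1\cup K_2 .$$

**Proposition 4.1.** *The cone $K$ is closed and satisfies (K1) and (K2). On $W\times[0,1]$ we have $|G|\ge\min\{1,\lambda_1,\dots,\lambda_k\}$.*

*Proof.* **Step 1: two charts.** Choose smooth functions $\beta_j$ on $\mathbb R$ with disjoint supports, such that $\beta_j=1$ near $\tau_j([0,1])$. Put $\Gamma_1=G$ and
$$\Gamma_2(\zeta,m)=(D\Psi_m)(\zeta)+\sum_j\frac{\beta_j(m)}{\lambda_j}\,(D\Psi_{\tau_j^{-1}(m)})(S_j\zeta).$$
Since $\Psi_m$ is supported in $O$, for $m\in[0,1]$ we have
$$\begin{aligned}G(\zeta,m)&=\Gamma_2(\zeta,m)&&\text{if }\tfrac12\le|\zeta|\le1,\\ G(S_j\zeta,m)&=\lambda_j\Gamma_2(\zeta,\tau_j(m))&&\text{if }1\le|\zeta|\le2.\end{aligned}\tag{4.5}$$
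Let $E_1$ and $E_2$ be compact neighbourhoods of $W_1$ and $\{\frac12\le|\zeta|\le2\}$ respectively, with $E_i\subset\operatorname{int}\{\chi_i=1\}$. Then
$$K_i\subset\mathcal M_i:=\{t\Gamma_i(\zeta,m):\ t\in\mathbb R,\ \zeta\in E_i,\ m\in[-1,2]\}.$$

For $\zeta\in E_i$, the sum over $j$ contributes nothing to block $i$ of $\Gamma_i(\zeta,m)$. That block is therefore the complex-linear map $w\mapsto(1,\zeta,m)w$. This gives the lower bound on $|G|$, and hence shows that each $K_i$ is closed.

Since $\Gamma_i$ is smooth, any $Z=t\Gamma_i(\zeta,m)$ and $Z'=t'\Gamma_i(\zeta',m')$ in $\mathcal M_i$ satisfy
$$|Z-Z'|\le C\big(|t-t'|+|t||\zeta-\zeta'|+|t||m-m'|\big)\le C'\,|t(1,\zeta,m)-t'(1,\zeta',m')| .$$
The square of the last norm is the sum of the determinants of the three $2\times2$ matrices forming block $i$ of $Z-Z'$. So there is a null form $P_i$ with
$$P_i(Z-Z')\ge|Z-Z'|^2\qquad(Z,Z'\in\mathcal M_i).\tag{4.6}$$

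**Step 2: four more null forms.** Let $Z_a$ denote the row of $Z$ corresponding to the component $a$. Define
$$J_{i\sigma}(Z)=\sum_{(a,a')\in\mathcal I_{i\sigma}}Z_a\wedge Z_{a'} .$$
The row $G_a=\nabla a+\sum_j\lambda_j(\nabla a)\circ S_j^{-1}$ is supported in the shadow of $\operatorname{supp}a$. Each pair is supported in a simple set, so $G_a\wedge G_{a'}=\mathcal T(\nabla a\wedge\nabla a')$. By (4.3) and (4.4),
$$J_{i\sigma}(G(y,m))=\mathcal Tg_i(y)\qquad(y\in W).$$
The function $\mathcal Tg_i$ is nonnegative, and it is positive on the compact set $\widehat L_i\supset W\setminus W_i$. Hence, for some $c>0$,
$$J_{i\sigma}\ge0\ \text{ on }K,\qquad J_{i\sigma}\ge c|\cdot|^2\ \text{ on }K\setminus K_i.\tag{4.7}$$

**Step 3: proof of (K2).** Let $A\notin K$. Consider pairs $(a,a')$ and $(b,b')$ with labels $1$ and $2$, or with labels $+$ and $-$. By (4.2), the minors $Z_a\wedge Z_b$ and $Z_a\wedge Z_{b'}$ vanish on $K$. If one of them is nonzero at $A$, then that minor or its negative is the required form.

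Otherwise, the Plücker identity gives, for all such pairs,
$$(A_a\wedge A_{a'})(A_b\wedge A_{b'})=(A_a\wedge A_b)(A_{a'}\wedge A_{b'})-(A_a\wedge A_{b'})(A_{a'}\wedge A_b)=0 .$$
So there is $i\in\{1,2\}$ such that $A_a\wedge A_{a'}=0$ for all pairs labelled $i$. Likewise there is $\sigma\in\{+,-\}$ with the same property. Thus $J_{i\sigma}(A)=0$.

By (4.6) and Lemma 3.2, there is an admissible $q$ with $q(A)>0$ and $q\le0$ on $K_i$. By (4.7), the form $q-\mu J_{i\sigma}$ is nonpositive on all of $K$ for large $\mu$. It is admissible and positive at $A$.

**Step 4: proof of (K1).** Let $A_0=tG(y,m)$, with $t\ne0$, $y\in W$ and $m\in[0,1]$. By (4.2), we can choose $i$ and $\sigma$ with $y\notin\widehat U_i\cup\widehat U_\sigma$. Then $y\in W_i$. Every function in the list $\mathcal I_{i\sigma}$ vanishes near $y$ and near each $S_j^{-1}y$. Write $J=J_{i\sigma}$, and call the corresponding twelve rows the *$J$-rows*.

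Write $A_0=t_0\Gamma_i(\zeta_0,m_0)$, using (4.5) if $i=2$. We claim that the $J$-rows of $\Gamma_i$ vanish near $(\zeta_0,m_0)$.

- If $i=1$, this is immediate from the definition of $G$.
- If $i=2$ and $y=\zeta_0$, then $|\zeta_0|\le1$. All the points $S_j\zeta_0$ lie outside $O$, so the listed functions vanish near them, as well as near $\zeta_0$.
- If $i=2$ and $y=S_j\zeta_0$, then only $\beta_j$ is nonzero near $m_0=\tau_j(m)$. The listed functions vanish near both $\zeta_0$ and $S_j\zeta_0$.

For a matrix $Z$, let $(w_1,w_2,w_3)\in\mathbb C^3$ be the first column of its block $i$. Define
$$t(Z)=\operatorname{Re}w_1,\qquad\Pi(Z)=t(Z)\,\Gamma_i\Big(\frac{w_2}{t(Z)},\frac{\operatorname{Re}w_3}{t(Z)}\Big).$$
On a small open cone $U\ni A_0$, the map $\Pi$ is smooth and $1$-homogeneous. It takes values in $\mathcal M_i$, fixes each point of $\mathcal M_i\cap U$, and has vanishing $J$-rows.

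Since $J(A_0)=0$, (4.7) lets us shrink $U$ so that $K\cap U\subset K_i$. Then every $A\in K\cap U$ is fixed by $\Pi$ and has vanishing $J$-rows. In particular, $J(Z-A)=J(Z)$ for all $Z$.

Set $P=P_i+\mu J$, and let $A\in K\cap U$. If $Z\in K_i\cup\Pi(U)$, then $J(Z)\ge0$, and (4.6) gives $P(Z-A)\ge|Z-A|^2$. If $Z\in K\setminus K_i$, then $P_i(A)\ge|A|^2$, Young's inequality and (4.7) give
$$P(Z-A)\ge\tfrac12|A|^2-C|Z|^2+\mu c|Z|^2\ge\tfrac14|Z-A|^2$$
for large $\mu$. So $4P$ satisfies (K1). ∎

## 5. Proofs of Theorems B and C

**The map.** For finite words $\alpha$ in $\{1,\dots,k\}$, define recursively
$$S_{\alpha j}=S_\alpha\circ S_j,\qquad\lambda_{\alpha j}=\lambda_\alpha\lambda_j,\qquad m_{\alpha j}=\tau_j(m_\alpha),$$
starting from $S_\emptyset=\mathrm{id}$, $\lambda_\emptyset=1$ and $m_\emptyset=0$. Put
$$u=\sum_\alpha r^{|\alpha|}\lambda_\alpha\,\Psi_{m_\alpha}\circ S_\alpha^{-1}.\tag{5.1}$$
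The terms with $|\alpha|=l$ have disjoint supports, and their sum has squared $W^{1,2}$ norm at most $C\varrho^l$. Thus $u\in W^{1,2}(\mathbb R^2,\mathbb R^{60})$, with compact support in $D_4$. The sum is locally finite outside $\mathcal C$, so $u$ is smooth there.

The cells $S_\alpha(W)$ cover $\overline D_1\setminus\mathcal C$. On $S_\alpha(W)$, only the terms indexed by $\alpha$ and its children $\alpha j$ contribute. Indeed, the terms of proper ancestors vanish there because $O$ omits every $S_j(\overline D_1)$. Later descendants are supported in $\bigcup_jS_{\alpha j}(D_{1/10})$. Words not comparable with $\alpha$ give terms supported outside $S_\alpha(D_4)$. Therefore
$$Du(S_\alpha y)=\lambda_\alpha G(y,m_\alpha)\in K\qquad(y\in W).\tag{5.2}$$
Outside $D_1$ we have $u=\Psi_0$. There $|Du|\le M_0:=1+\max_{m\in[0,1]}\|D\Psi_m\|_\infty$.

**The integrand.** For $n>2$, regard planar maps as independent of $x_3,\dots,x_n$. Write matrices as $Z=(Z',Z'')$, where $Z'$ consists of the first two columns, and replace $K$ by $K\times\{0\}$.

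Condition (K1) persists, with the map $Z\mapsto(\Pi(Z'),0)$ and the form $P(Z')$. For (K2), use $|Z''|^2$ if $A''\ne0$, and $q(Z')$ otherwise. So Proposition 3.1 provides an integrand $f$ on $\mathbb R^{60\times n}$ for every $n\ge2$. Smoothness and homogeneity give $|D^jf(z)|\le C_j(1+|z|)^{2-j}$.

*Proof of Theorem B.* Let $\Sigma=\mathcal C\times(-1,1)^{n-2}$. By (4.1), $\dim_{\mathcal H}\Sigma>d$ for small $r$. Take all $\lambda_j=1$ for (a), and all $\lambda_j=2$ for (b).

By (5.2) and Proposition 4.1, $Du\in K$ and $|Du|\ge1$ a.e. in $\Omega$. Thus $f(Du)=0$ a.e. Since $f\ge0$, the map $u$ minimizes $\int_\Omega f(Dv)$ over $u+W_0^{1,2}$. It also minimizes for the integrand $f+2P_0$, which has all the stated properties.

In case (a), $Du$ is bounded by (5.2), so $u$ is Lipschitz. Block $1$ of $G$ vanishes for $|y|=1$ and has norm at least $1$ on $W_1$. Hence $Du$ oscillates by at least $1$ on every cell. Every neighbourhood of a point of $\mathcal C$ contains a cell, so $u$ is not $C^1$ in it.

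In case (b), $|Du|\ge2^l$ on cells of generation $l$. If $x\in\mathcal C$ and $2r^l\le s<2r^{l-1}$, the disc of radius $s$ about $x$ contains such a cell. The mean of $|Du|$ on that disc is therefore at least $c\,2^l$, with $c>0$ independent of $l$. This proves (b). ∎

*Proof of Theorem C.* Multiply $f$ by a smooth nonnegative function that vanishes on $\{|Z|\le M_0\}$ and equals $1$ outside a larger ball. The product $\hat f$ satisfies (H1)–(H5), with $g=f$ in (H3). It is nonnegative and vanishes on
$$\mathcal Z=K\cup\{|Z|\le M_0\}.$$
So every $W^{1,2}$ map with gradient a.e. in $\mathcal Z$ is a minimizer for $\hat f$.

It suffices to construct planar maps. A *copy* of a map $v$ is a map $x\mapsto s\,v((x-x_0)/s)$ with $s>0$. Every copy of $u$ has gradient in $\mathcal Z$ a.e. in the plane.

**(a)** Take all $\lambda_j=2$. Since $F$ is compact and nowhere dense, we can choose inductively a sequence of disjoint closed discs in $D_1\setminus F$ such that every neighbourhood of every point of $F$ contains one of them. Place a copy of $u$ in each disc.

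The sum lies in $W^{1,2}$, because the energy of each copy is bounded by a fixed multiple of the area of its disc. It is a minimizer, and its gradient is unbounded near every point of $F$.

**(b)** Take $\lambda_1=2$ and $\lambda_j=\frac12$ for $j\ge2$. For $l\ge1$, let $\alpha_l$ be the word consisting of $l$ ones followed by $l$ twos. Then $\lambda_{\alpha_l}=1$. Let $u_l$ be obtained from (5.1) by deleting the terms of all proper descendants of $\alpha_l$.

Outside $S_{\alpha_l}(D_1)$ we have $u_l=u$. Inside this disc only the term of $\alpha_l$ remains, so $|Du_l|\le M_0$ there. Thus $Du_l\in\mathcal Z$ a.e., and the maps $u_l$ are bounded in $W^{1,2}$.

Moreover, $u_l$ vanishes on $S_{\alpha_l1}(D_1)$. Choose a closed axis-parallel square $H_l$ in this disc, of side $8\sigma_l$ with $\sigma_l\le\frac12$. The cell indexed by $l$ ones is disjoint from $H_l$ and lies within distance $2r^l$ of each point of $H_l$. On this cell $|Du_l|\ge2^{l-1}$. Hence
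$$\int_{B_{2r^l}(x)\setminus H_l}|Du_l|\ge c\,2^l\,|B_{2r^l}|\qquad(x\in H_l).\tag{5.3}$$

Start with one closed square in $D_1$, of area $a_0$. At stage $l$, divide each surviving square into $n_l^2$ equal squares. In each of them place a copy of $u_l$, identifying the square with $[-4,4]^2$. The corresponding copies of $H_l$ are the new surviving squares.

Their total area is $a_l=a_0\prod_{j\le l}\sigma_j^2$, whatever the numbers $n_j$ are. Choose $n_l$ so large that their side length satisfies $s_l\le a_{l+1}^{\,l+1}$.

The maps placed at stage $l$ have total squared $W^{1,2}$ norm at most $Ca_{l-1}\le C4^{-l}$. They are supported where all earlier maps vanish. Hence the sum $w$ of all these maps lies in $W^{1,2}$ and has gradient in $\mathcal Z$ a.e. It is a minimizer.

Let $E$ be the set of points that survive every stage. By (5.3), $\limsup_{s\to0}(|Dw|)_{B_s(x)}=\infty$ for every $x\in E$.

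Let $\pi$ be the probability measure on $E$ that gives equal mass to the surviving squares of each stage. For $l\ge2$ and $s_l\le s<s_{l-1}$,
$$\pi(B_s(x))\le Cs^2/a_l\le Cs^{2-1/l}.$$
By the mass distribution principle [F, Ch. 4], $\dim_{\mathcal H}E=2$. So $E\times(-1,1)^{n-2}$ has dimension $n$. ∎
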